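\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\title{On large abelian ideals of nilpotent Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nilpotent Lie algebra of dimension $n$ always has an abelian ideal of dimension about $\sqrt{2n}$, and there are examples with no abelian subalgebra of dimension above $\sqrt{8n}$. Which of the two estimates is correct? We answer this question over the complex numbers. For all large $n$, the dimension that can be guaranteed is exactly $\lceil\sqrt{8n+12}\,\rceil-4$. For commutative subalgebras of arbitrary complex Lie or associative algebras we find the answer up to an additive constant. We also show that every group of order $p^n$ has an abelian subgroup of order at least $p^{(2-o(1))\sqrt n}$, which improves the classical exponent $\sqrt{2n}$.
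\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a finite-dimensional complex Lie algebra, and let $\alpha(L)$ be the largest dimension of an abelian subalgebra of $L$. How large can $L$ be if
\[
    \alpha(L)\le a\,?
\]
The question comes from group theory. By a classical argument of Miller and Burnside, a group of order $p^n$ has a normal abelian subgroup of order $p^a$ with $a(a+1)/2\ge n$; see \cite[III.7.3]{Hup}. In 1978 Ol'shanskii \cite{Ols} found groups of order $p^n$ with no abelian subgroup of order above $p^{\sqrt{8n}}$.

The same gap occurs for algebras. Milentyeva \cite{Mil1} showed that the maximal dimension of $L$ lies between $a^2/8+O(a)$ and $a^2/2+O(a)$, and she obtained similar bounds for associative algebras. The case of nilpotency class two is completely understood through the work of Buhler, Gupta and Harris \cite{BGH} and Milentyeva \cite{Mil2}. There the maximal dimension, for $a\ge6$, is
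\[
    F(a)=a+\left\lfloor\frac{a^2+4}{8}\right\rfloor .
\]
To the best of our knowledge, the coefficient $1/2$ has not been improved for nilpotent Lie algebras of arbitrary class, or for $p$-groups.

We prove that, for all large $a$, the maximal dimension of a nilpotent $L$ of any class is $F(a)$, and that only algebras of class two attain it. Consequently, for large $n$, every nilpotent complex Lie algebra of dimension $n$ has an abelian ideal of dimension at least
\[
    \left\lceil\sqrt{8n+12}\,\right\rceil-4,
\]
and this is best possible.

We use the Borel fixed point theorem in the way that Omladi\v c, Radjavi and \v Sivic \cite{ORS}, following \cite{DKK}, used it for spaces of matrices with commutators of bounded rank. Rank conditions on commutators define a closed subset of a Grassmannian, so an extremal subspace may be assumed to be invariant under a triangular group. Here we first find a subalgebra of class two and of small codimension. The fixed point theorem replaces it by an ideal, on which all of $L$ acts by derivations. We then show that a nearly extremal algebra of class two leaves no room for such an action.

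Without nilpotency we show that the maximal dimension lies between $F(a)+1$ and $F(a)+8a$ for large $a$. This determines the least value of $\alpha(L)$ in dimension $n$ up to an additive constant. For $p$-groups we narrow the gap but do not close it: we replace $\sqrt{2n}$ by $2\sqrt n-O(\log n)$, for subgroups that need not be normal.

\section{Some preliminary results}

All vector spaces and algebras are complex and finite-dimensional. We write $L^1=L$ and $L^{i+1}=[L,L^i]$, so that $L$ has class at most $c$ when $L^{c+1}=0$. We begin with the classical argument.

\begin{lemma}\label{classical}
A solvable Lie algebra $L$ with $\alpha(L)\le a$ has a nilpotent ideal of codimension at most $a$. If $L$ is nilpotent, then $\dim L\le a(a+1)/2$.
\end{lemma}

\begin{proof}
Let $A$ be a maximal abelian ideal and $C$ its centralizer. If $C\ne A$, then Lie's theorem gives an $L$-invariant line in $C/A$, and hence a larger abelian ideal. So $C=A$, and $L/A$ acts faithfully on $A$ by triangular matrices of size at most $a$. The elements that act with zero diagonal form an ideal $M$ of codimension at most $a$. We have $M^a\subseteq A$ and hence $M^{2a}=0$. If $L$ is nilpotent, then $M=L$ and $\dim L\le a+\binom a2$.
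\end{proof}

Let $\omega\colon V\times V\to W$ be an alternating bilinear map. For a subspace $U\subseteq V$ put $U^\perp=\{v\in V;\ \omega(v,U)=0\}$, and call $U$ \emph{isotropic} if $U\subseteq U^\perp$. We say that $\omega$ is \emph{$m$-bounded} if all isotropic subspaces have dimension at most $m$. We quote the main theorem of \cite{BGH} for the complex field.

\begin{thm}[Buhler--Gupta--Harris]\label{bgh}
Let $\dim V=N$ and $\dim W=k\ge2$. Every alternating map $V\times V\to W$ has an isotropic subspace of dimension $\lfloor(2N+k)/(k+2)\rfloor$, and some such map has no larger isotropic subspace.
\end{thm}

In other words, for $k\ge2$ an $m$-bounded map exists if and only if $N\le m+\lceil km/2\rceil$. For $k\le1$ an $m$-bounded map has $N\le2m$. So every $m$-bounded map satisfies
\begin{equation}\label{crude}
    \dim V\le \frac m2\dim W+2m .
\end{equation}

The map $\omega$ makes $V\oplus W$ a Lie algebra of class at most two, with $W$ central. If $\omega$ is $m$-bounded, then the abelian subalgebras of $V\oplus W$ have dimension at most $m+\dim W$. Conversely, if $H$ has class at most two and $\alpha(H)\le a$, then the bracket induces an $(a-\dim H^2)$-bounded map with $V=H/H^2$ and $W=H^2$. This gives the result of \cite{Mil2}.

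\begin{lemma}\label{classtwo}
If $H$ has class at most two and $\alpha(H)\le a$, then $\dim H\le a+a^2/8+1$. For $a\ge6$ the maximal dimension of such an $H$ is $F(a)$.
\end{lemma}

\begin{proof}
Put $k=\dim H^2$. If $k=0$, then $\dim H\le a$. If $k=1$, then $\dim H\le2a-1$, which is at most $a+a^2/8+1$, and at most $F(a)$ when $a\ge6$. If $k\ge2$, then
\[
    \dim H\le a+\lceil k(a-k)/2\rceil\le F(a).
\]
For $a\ge6$, Theorem \ref{bgh} with $k=\lfloor a/2\rfloor$ provides an algebra $V\oplus W$ for which equality holds.
\end{proof}

The next lemma is the Lie algebra version of a known fact about $p$-groups. That fact is due to Thompson \cite{Tho} for $i=2$ and to Gonz\'alez-S\'anchez and Klopsch \cite{GK} in general. Sabatini \cite{Sab} used the case $i=2$ to find large subgroups of class two.

\begin{lemma}\label{thompson}
Let $L$ be nilpotent and $i\ge2$. Among the subalgebras $H$ for which $\dim H-\dim H^i$ is maximal, choose one of least dimension. Then $H^{i+1}=0$.
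\end{lemma}

\begin{proof}
Otherwise there is a nonzero functional $\xi$ on $H^{i+1}$ that vanishes on $H^{i+2}$. The pairing $(x,v)\mapsto\xi([x,v])$ on $H\times H^i$ is nonzero, so its kernels $C\subseteq H$ and $M\subseteq H^i$ have the same positive codimension. Since $[H^2,H^i]\subseteq H^{i+2}$, the space $C$ contains $H^2$ and is a subalgebra.

For $c\in C^i$, the operator $\ad c$ is a linear combination of products $\ad c_1\cdots\ad c_i$ with $c_1,\dots,c_i\in C$. Therefore $[c,H]\subseteq[C,H^i]\subseteq\ker\xi$, and so $C^i\subseteq M$. It follows that $\dim C-\dim C^i\ge\dim H-\dim H^i$, against the choice of $H$.
\end{proof}

Repeated use of the lemma halves the class at each step.

\begin{prop}\label{halving}
Let $L$ be nilpotent of class at most $2^s+1$, and let $\alpha(L)\le a$. Then $L$ has a subalgebra of class at most two and of codimension at most $sa$.
\end{prop}

\begin{proof}
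We use induction on $s$, the case $s=0$ being trivial. For $s\ge1$ put $i=2^{s-1}+1$. Since $[L^i,L^i]\subseteq L^{2i}=0$, we have $\dim L^i\le a$. The subalgebra $H$ of Lemma \ref{thompson} has class at most $2^{s-1}+1$, and
\[
    \dim H\ge\dim L-\dim L^i\ge\dim L-a.
\]
Now apply the inductive hypothesis to $H$.
\end{proof}

Together with Lemmas \ref{classical}, and \ref{classtwo}, this already gives $\dim L\le a^2/8+O(a\log a)$ for nilpotent $L$.

\section{The main result}

To reach the exact bound we need an ideal in place of the subalgebra of Proposition \ref{halving}. We obtain it from the Borel fixed point theorem \cite[Theorem 10.4]{Bor}: \emph{a regular action of a connected solvable linear algebraic group on a nonempty projective variety has a fixed point.} For abelian $K$ the following lemma is due to Burde and Ceballos \cite{BC}.

\begin{lemma}\label{borel}
Let $L$ be solvable, and let $K$ be a subalgebra of class at most two. Then $L$ has an ideal $H$ of class at most two with $\dim H=\dim K$ and $\dim H^2\le\dim K^2$. In particular, $L$ has an abelian ideal of dimension $\alpha(L)$.
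\end{lemma}

\begin{proof}
Put $r=\dim K$, and let $X$ be the set of $r$-dimensional subspaces $H\subseteq L$ such that
\begin{enumerate}[(A)]
  \item $[H,H]\subseteq H$ and $[H,[H,H]]=0$;
  \item $\dim\,[H,H]\le\dim K^2$.
\end{enumerate}
On a standard affine chart of the Grassmannian, $H$ has a basis $h_1,\dots,h_r$ that depends polynomially on the coordinates. Condition (A) says that the vectors $h_l$ and $[h_i,h_j]$ together have rank at most $r$, and that all $[h_l,[h_i,h_j]]$ vanish. Condition (B) bounds the rank of the vectors $[h_i,h_j]$. These conditions are closed, so $X$ is a projective variety. It contains $K$ and is invariant under the automorphisms of $L$.

Choose a basis of $L$ in which all the operators $\ad x$ are upper triangular. Let $G$ be the identity component of the group of upper triangular automorphisms of $L$. This group is connected and solvable, so it fixes some $H\in X$. It contains $\exp(t\ad x)$ for all $x\in L$ and $t\in\mathbb C$. Differentiating at $t=0$ gives $[x,H]\subseteq H$.
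\end{proof}

Next we study derivations. A \emph{nilpotent derivation} of an alternating map $\omega\colon V\times V\to W$ is a pair of nilpotent operators on $V$ and on $W$, both denoted by $x$, such that
\[
    x\,\omega(v,v')=\omega(xv,v')+\omega(v,xv').
\]
Choose Jordan bases of $V$ and $W$. Give the vectors $e,xe,\dots,x^{J-1}e$ of a Jordan chain of length $J$ the \emph{weights} $J-1,J-3,\dots,1-J$. Let $V_{\le i}$ be the span of the basis vectors of weight at most $i$. For $i\ge0$, let $v_i$ be the number of chains in $V$ of length greater than $i$. Define $W_{\le i}$ and $w_i$ in the same way. Counting in each chain separately gives, for $i\ge0$,
\begin{equation}\label{chains}
    \dim V=\sum_{l\ge0}v_l,\qquad
    \dim(V_{\le-i}\cap\ker x)=v_i,\qquad
    \sum_{l\ge i}v_l\le2\dim V_{\le-i},
\end{equation}
and
\begin{equation}\label{ranks}
    \codim V_{\le0}=\dim V_{\le-1}\le\rank x|_V\le2\dim V_{\le-1}.
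\end{equation}
The same relations hold in $W$. The following property of these filtrations is standard; compare \cite[1.6]{Del}.

\begin{lemma}\label{weights}
We have $\omega(V_{\le i},V_{\le l})\subseteq W_{\le i+l}$ for all integers $i,l$.
\end{lemma}

\begin{proof}
The space $V$ is an $\mathfrak{sl}_2$-module with the given weights and with lowering operator $x$. Decomposing $V\otimes V$ into irreducible modules gives a Jordan basis for $x\otimes1+1\otimes x$ whose weights are the tensor product weights. The linear map $\omega\colon V\otimes V\to W$ intertwines this operator with $x$. So it sends the first vector of a chain of length $J$ into $\ker x^J$, which is contained in $W_{\le J-1}$. As $x$ lowers weights by two, every basis vector of weight $t$ is sent into $W_{\le t}$.
\end{proof}

When the Jordan chains are few and long, the term $2m$ in \eqref{crude} is too large for our purposes. We then use the following lemma, whose proof adapts the Chern class argument of \cite{BGH}.

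\begin{lemma}\label{invariant}
Let $x$ be a nilpotent operator on $E$ with $b$ Jordan blocks, all of size five. Let $u,\beta\ge1$ and $b\ge4\beta u$. Then any $\beta$ scalar alternating forms on $E$ have a common $x$-invariant isotropic subspace of dimension $5u$.
\end{lemma}

\begin{proof}
Add $\varepsilon\,\mathrm{Diag}(1,\dots,5)$ to each Jordan block. By compactness of the Grassmannian, it suffices to prove the claim for the resulting operators with $\varepsilon\ne0$. For such an operator, $E$ is the direct sum of five eigenspaces of dimension $b$. We label them $E_i$, $i\in\mathbb Z/5$, and look for an isotropic subspace $\bigoplus U_i$ with $U_i\subseteq E_i$ and $\dim U_i=u$.

On $\prod_i\mathrm{Gr}(u,E_i)$ let $\mathcal U$ be the sum of the five tautological bundles $\mathcal U_i$. The forms define a section of $(\wedge^2\mathcal U^*)^{\oplus\beta}$, and we need this section to have a zero. It is enough to show that the top Chern class of the bundle is nonzero. If $Y_i$ is the list of Chern roots of $\mathcal U_i^*$, then this class is $P^\beta$, where
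\[
    P=\prod_{i\in\mathbb Z/5}Q(Y_i)\,R(Y_i,Y_{i+1})\,R(Y_i,Y_{i+2}).
\]
Here $Q(Y)=\prod_{s<t}(y_s+y_t)$ and $R(Y,Y')=\prod_{s,t}(y_s+y'_t)$.

We use three facts on Schur polynomials \cite[Chapter I]{Mac}. First, $Q=s_\delta$ with $\delta=(u-1,\dots,1,0)$. Second, by the dual Cauchy identity, $R(Y,Y')$ is a sum of products $s_\mu(Y)s_\nu(Y')$, one of which is $s_{(u,\dots,u)}(Y)$. Third, $s_\mu s_\nu$ is a nonnegative combination of Schur polynomials in which $s_{\mu+\nu}$ occurs. Hence $P^\beta$ is a nonnegative combination of products $\prod_i s_{\lambda^{(i)}}(Y_i)$, and the product with
\[
    \lambda^{(i)}=\beta\bigl(\delta+(2u,\dots,2u)\bigr)\quad\text{for all }i
\]
has a positive coefficient.

In cohomology, the products in which all parts are at most $b-u$ form a basis, and the other products vanish \cite[Chapter 14]{Ful}. Since $\beta(3u-1)\le b-u$, the class $P^\beta$ is nonzero.
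\end{proof}

We can now show that a derivation of large rank strengthens \eqref{crude}.

\begin{prop}\label{derivation}
Let $\omega\colon V\times V\to W$ be $m$-bounded, where $m\ge40$, and put $k=\dim W$. If $\omega$ has a nilpotent derivation $x$ whose rank on $W$ is $j$, then
\[
    \dim V\le\frac{km}2-\frac{jm}{20}+82m .
\]
\end{prop}

\begin{proof}
Let $i_0$ be the least integer $i\ge40$ with $w_{2i-16}=0$. We estimate the numbers $v_i$ in three ranges.

First let $0\le i<40$. By Lemma \ref{weights} and the derivation rule, the restriction of $\omega$ to $V_{\le-i}\cap\ker x$ has values in $W_{\le-2i}\cap\ker x$. So \eqref{crude} and \eqref{chains} give
\[
    v_i\le\frac m2w_{2i}+2m .
\]

Next let $40\le i<i_0$, and put $\beta=w_{2i-16}\ge1$. Let $E$ be spanned by the last five vectors of each of the $v_i$ chains of length greater than $i$. Then $E\subseteq V_{\le8-i}$, so $\omega(E,E)\subseteq W'$, where $W'=W_{\le16-2i}$. The space $W'\cap\ker x$ has dimension $\beta$. Choose functionals $\xi_1,\dots,\xi_\beta$ on $W'$ that separate its points.

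Suppose that $U\subseteq E$ is $x$-invariant and isotropic for all the forms $\xi_l\circ\omega$. Then the span of $\omega(U,U)$ is $x$-invariant and meets $\ker x$ trivially. As $x$ is nilpotent, this span is zero. Thus $U$ is isotropic for $\omega$, and $\dim U\le m$. Lemma \ref{invariant} with $u=\lceil(m+1)/5\rceil$ now shows that
\[
    v_i<4u\beta\le\frac{4(m+5)}5\,\beta\le\frac{9m}{10}\,w_{2i-16}.
\]

Finally, $W_{\le-2i_0}=0$. So $V_{\le-i_0}$ is isotropic, and \eqref{chains} gives $\sum_{i\ge i_0}v_i\le2m$.

Put $S=w_1+w_3+\dots+w_{79}$ and $T=\sum_{l\ge80}w_l$, so that $\sum_{i<40}w_{2i}=k-S-T$. The sequence $w_l$ is nonincreasing, and therefore
\[
    j=\sum_{l\ge1}w_l\le2S+T,\qquad
    \sum_{i\ge40}w_{2i-16}\le9w_{64}+\frac T2\le\frac{9S}{32}+\frac T2 .
\]
Adding the estimates for the three ranges, we get
\begin{align*}
    \dim V&\le\frac m2(k-S-T)+\frac{9m}{10}\left(\frac{9S}{32}+\frac T2\right)+82m\\
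          &\le\frac{km}2-\frac m{20}(2S+T)+82m ,
\end{align*}
which proves the proposition.
\end{proof}

\begin{thm}\label{main}
There is an integer $a_0$ with the following property. If $a\ge a_0$ and $L$ is a nilpotent Lie algebra with $\alpha(L)\le a$, then $\dim L\le F(a)$. This bound is attained, and every $L$ that attains it has class two.
\end{thm}

\begin{proof}
Assume that $a$ is large and $n=\dim L\ge F(a)$. By Lemma \ref{classtwo} it suffices to show that $L$ has class at most two. All implied constants below are absolute.

Let $\nu$ be the maximum of $\dim K-\dim K^2$ over the subalgebras $K$ of $L$. The class of $L$ is at most $n\le a(a+1)/2$. So Proposition \ref{halving} gives a subalgebra of class at most two and of codimension $O(a\log a)$. Its derived algebra is abelian and thus has dimension at most $a$. Hence $\nu\ge n-O(a\log a)$.

By Lemma \ref{thompson}, the value $\nu$ is attained by a subalgebra of class at most two. By Lemma \ref{borel}, it is then attained by an \emph{ideal} $H$ of class at most two. The codimension $d$ of $H$ satisfies $d=O(a\log a)$, and our aim is to prove that $d=0$.

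Put $W=H^2$, $V=H/W$, $k=\dim W$ and $m=a-k$. The bracket induces an $m$-bounded map $\omega\colon V\times V\to W$. We have
\begin{equation}\label{large}
    \dim H\ge a+\frac{a^2}8-d-1,\qquad \dim V\ge\frac{a^2}8-d-1 .
\end{equation}
If $m<a/3$, then \eqref{crude} would give $\dim V\le a^2/9+a$. So $m\ge a/3$.

We first claim that
\begin{equation}\label{fewlow}
    \text{if $U$ is isotropic and }\codim U^\perp\le\frac a{16}\dim U,
    \text{ then }\dim U\le u_0,
\end{equation}
where $u_0=16(d+2)/a=O(\log a)$. Write $u=\dim U$ and $t=\codim U^\perp$. The map induced by $\omega$ on $U^\perp/U$ is $(m-u)$-bounded. Applying Lemma \ref{classtwo} to the algebra $(U^\perp/U)\oplus W$ gives
\[
    \dim H-t-u\le a-u+\frac{(a-u)^2}8+1 .
\]
By \eqref{large} and $u\le a$, it follows that $ua/8\le u(2a-u)/8\le d+t+2$. Since $t\le ua/16$, this proves \eqref{fewlow}.

Now let $x\in L$. Because $H$ is an ideal, $\ad x$ induces a nilpotent derivation of $\omega$. Let $j$ be its rank on $W$. As $km/2\le a^2/8$, Proposition \ref{derivation} and \eqref{large} give $jm/20\le d+1+82m$. Hence $j=O(\log a)$.

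To bound the rank on $V$, choose a maximal isotropic subspace $U$ of $V_{\le-1}$, and put $u=\dim U$. We have $\omega(U,V_{\le0})\subseteq W_{\le-1}$, and $\dim W_{\le-1}\le j$ by \eqref{ranks}. So $U^\perp$ cuts out a subspace of codimension at most $uj$ both in $V_{\le0}$ and in $V_{\le-1}$. By maximality $U^\perp\cap V_{\le-1}=U$. Using \eqref{ranks} again, we get
\[
    \dim V_{\le-1}\le u(j+1),\qquad \codim U^\perp\le u(2j+1).
\]
Thus $u\le u_0$ by \eqref{fewlow}, and the rank of $\ad x$ on $V$ is at most $2u_0(j+1)=O(\log^2a)$.

For $x,y\in L$, the space $[y,H]$ therefore lies in the sum of $W$ and a space of dimension $O(\log^2a)$. Since $\dim\,[x,W]=O(\log a)$, the space $[x,[y,H]]$ has dimension $O(\log^2a)$. By the Jacobi identity there is a number $r=O(\log^2a)$ such that
\begin{equation}\label{breadth}
    \dim\,[[x,y],H]\le r\quad\text{for all }x,y\in L .
\end{equation}

We use this to improve the bound on $d$. By Lemma \ref{classical}, the algebra $L/H$ has an abelian subalgebra $L_1/H$ whose dimension $d_1$ satisfies $d\le d_1(d_1+1)/2$. We have $W\subseteq L_1^2\subseteq H$, and the maximality of $\nu$ gives
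\[
    d_1\le\dim L_1^2/W .
\]
For $y\in L_1$ define $T_y\colon L_1\to V$ by $T_y(z)=[y,z]+W$. Let $U$ be a maximal isotropic subspace of the image of $T_y$. Every vector of $U$ is represented by a single commutator, so $\codim U^\perp\le r\dim U$ by \eqref{breadth}. Hence $\dim U\le u_0$ by \eqref{fewlow}, and the maximality of $U$ gives
\[
    \rank T_y\le(r+1)u_0=O(\log^3a).
\]

Choose $y_0$ so that $b=\rank T_{y_0}$ is as large as possible. As in \cite{Fla}, every $T_y$ maps $\ker T_{y_0}$ into the image of $T_{y_0}$, since otherwise $T_{y_0}+\varepsilon T_y$ would have larger rank for small $\varepsilon\ne0$. Let $z_1,\dots,z_b$ span a complement of $\ker T_{y_0}$ in $L_1$. Then $L_1^2/W$ is spanned by the images of $T_{y_0},T_{z_1},\dots,T_{z_b}$. Consequently $d_1\le b(b+1)=O(\log^6a)$ and $d=O(\log^{12}a)$. In particular, $u_0<1$.

Suppose finally that there is an $x\in L\setminus H$. The subalgebra $H+\mathbb Cx$ has derived algebra $W+[x,H]$. By the maximality of $\nu$, there is an $h\in H$ with $[x,h]\notin W$. The image of $[x,h]$ in $V$ spans an isotropic line $U$, and $\codim U^\perp\le r\le a/16$ by \eqref{breadth}. Since $u_0<1$, this contradicts \eqref{fewlow}. So $L=H$.
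\end{proof}

\begin{cor}\label{ideals}
For all sufficiently large $n$, every nilpotent Lie algebra of dimension $n$ has an abelian ideal of dimension at least $\lceil\sqrt{8n+12}\,\rceil-4$. Some algebra of class two and dimension $n$ has no abelian subalgebra of larger dimension.
\end{cor}

\begin{proof}
The inequality $n\le F(a)$ is equivalent to $(a+4)^2\ge8n+12$. By Lemma \ref{classical}, $\alpha(L)$ tends to infinity with $n$. So the first claim follows from Theorem \ref{main} and Lemma \ref{borel}. For the second, put $a=\lceil\sqrt{8n+12}\,\rceil-4$ and take an $n$-dimensional subalgebra of an algebra that attains $F(a)$.
\end{proof}

\section{The case of arbitrary algebras}

We now drop the assumption of nilpotency. Associative algebras are not required to have an identity.

\begin{thm}\label{general}
The following hold for all sufficiently large $n$.
\begin{enumerate}[(a)]
  \item Every solvable Lie algebra of dimension $n$ has an abelian ideal of dimension at least $\sqrt{8n}-8$.
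  \item Every Lie algebra and every associative algebra of dimension $n$ has a commutative subalgebra of dimension at least $\sqrt{8n}-36$.
  \item Every nilpotent associative algebra of dimension $n$ has a commutative subalgebra of dimension at least $\lceil\sqrt{8n+12}\,\rceil-4$.
\end{enumerate}
Each of these classes contains an algebra of dimension $n$ whose commutative subalgebras have dimension at most $\lceil\sqrt{8n+12}\,\rceil-4$.
\end{thm}

\begin{proof}
Let $L$ be a Lie algebra of dimension $n$, and put $a=\alpha(L)$. Malcev \cite{Mal} computed $\alpha(S)$ for all simple Lie algebras $S$, and his values satisfy $\dim S\le7\alpha(S)$. (The largest ratio is $248/36$, for $E_8$.) So a Levi subalgebra of $L$ has dimension at most $7a$.

By Lemma \ref{classical}, applied to the radical, $L$ has a nilpotent subalgebra of codimension at most $8a$, or at most $a$ if $L$ is solvable. In particular $a$ tends to infinity with $n$. Theorem \ref{main} gives $n\le F(a)+8a$, which implies $8n\le(a+36)^2$. In the solvable case it gives $n\le F(a)+a$, which implies $8n\le(a+8)^2$, and Lemma \ref{borel} provides the ideal.

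An associative algebra is a Lie algebra under the commutator, and this Lie algebra is nilpotent if the associative algebra is. Every abelian Lie subalgebra generates a commutative associative subalgebra. This proves the rest of (b), and (c) follows from Corollary \ref{ideals}.

For the last claim take the example in Corollary \ref{ideals}. It becomes a nilpotent associative algebra with the same commutator under the product $xy=\frac12[x,y]$.
\end{proof}

Let $V\oplus W$ attain the bound $F(a)$, and adjoin the derivation that acts as $1$ on $V$ and as $2$ on $W$. Every element outside $V\oplus W$ acts invertibly on $V\oplus W$, so it lies in no abelian subalgebra of dimension two. Thus, for large $a$, the maximal dimension of a Lie algebra with $\alpha(L)\le a$ lies between $F(a)+1$ and $F(a)+8a$. We expect the lower value to be the true one, but have not proved it.

\begin{conj}
For all sufficiently large $a$, every complex Lie algebra with $\alpha(L)\le a$ has dimension at most $F(a)+1$.
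\end{conj}

\section{The case of $p$-groups}

The argument of Proposition \ref{halving} also works for finite $p$-groups. We write $\gamma_i(G)$ for the terms of the lower central series.

\begin{thm}
Let $G$ be a group of order $p^n$, $n\ge1$, and let $p^a$ be the largest order of an abelian subgroup of $G$. Then $G$ has a subgroup of class at most two and of index at most $p^{a\lceil\log_2n\rceil}$. Moreover,
\[
    a\ge2\sqrt n-2\log_2n-4 .
\]
\end{thm}

\begin{proof}
We first recall the proof of the group version of Lemma \ref{thompson}; see \cite{Tho,GK}. Fix $i\ge2$, and let $H$ be a subgroup of least order among those for which $|H:\gamma_i(H)|$ is maximal. Suppose that $\gamma_{i+1}(H)\ne1$. Choose a subgroup $N$ of index $p$ in $\gamma_{i+1}(H)$ that contains $\gamma_{i+2}(H)$. Commutation induces a nontrivial bimultiplicative pairing
\[
    H\times\gamma_i(H)\to\gamma_{i+1}(H)/N .
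\]
Its kernels $C\le H$ and $M\le\gamma_i(H)$ satisfy $|H:C|=|\gamma_i(H):M|>1$, and $C$ is normal in $H$. The three subgroups lemma and induction on $i$ give
\[
    [H,\gamma_i(C)]\le[H,\underbrace{C,\dots,C}_{i}]\le[\gamma_i(H),C]\le N .
\]
So $\gamma_i(C)\le M$ and $|C:\gamma_i(C)|\ge|H:\gamma_i(H)|$, a contradiction. Thus $H$ has class at most $i$. Its index is at most $|\gamma_i(G)|$, because $|H|\ge|G:\gamma_i(G)|$.

If $G$ has class at most $2^s+1$ with $s\ge1$, then $\gamma_i(G)$ is abelian for $i=2^{s-1}+1$. So $G$ has a subgroup of class at most $2^{s-1}+1$ and of index at most $p^a$. Starting from $s=\lceil\log_2n\rceil$ and repeating this step, we reach a subgroup $K$ of class at most two and of index at most $p^{sa}$.

Let $Z$ be the centre of $K$, of order $p^k$, and let $A$ be a maximal abelian subgroup of $K$. Then $A$ contains $Z$ and is its own centralizer in $K$. Commutation therefore embeds $K/A$ into $\mathrm{Hom}(A/Z,Z)$, a group of order at most $p^{k(a-k)}\le p^{a^2/4}$. Hence $n\le sa+a+a^2/4$. This gives $4n\le(a+2s+2)^2$, and the stated bound follows.
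\end{proof}

\noindent\textbf{Remark.} The gap between $2\sqrt n$ and Ol'shanskii's $\sqrt{8n}$ remains open. Since $n\le a(a+1)/2$, the subgroup $K$ has index $p^{O(a\log a)}$. So the best asymptotic constant for all $p$-groups is the same as the best constant for $p$-groups of class two.

\end{document}
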